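\documentclass[12pt,fleqn]{article}
\usepackage{latexsym,amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{observation}[theorem]{Observation}
\newenvironment{proof}[1][Proof]{\trivlist\item[\hskip\labelsep{\it #1.}]}{\hspace*{\fill}$\Box$\endtrivlist}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ran}{\mathbb{R}_{\rm an}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\gr}{\operatorname{gr}}

\begin{document}

\title{Real Picard--Vessiot fields and the Pfaffian closure}
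\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, in terms of the real Picard--Vessiot field and its Galois group, which solutions of linear differential equations are definable in the Pfaffian closure of an o-minimal structure with analytic cell decomposition. The proof attaches a Galois Lie algebra to the Pfaffian closure. The method also shows that the functions $\Gamma$ and $\zeta$, the solutions of the first Painlev\'e equation on a half-line and the Tracy--Widom distribution are not definable in the Pfaffian closure of $\Ran$.
\end{abstract}

\section{Introduction}

Let $\cR$ be an o-minimal expansion of the real field which admits analytic cell decomposition. The case to keep in mind is $\Ran$, whose definable sets are the globally subanalytic ones. The {\it Pfaffian closure} $\cP$ of $\cR$ is the smallest expansion of $\cR$ which defines the Rolle leaves of all its own $C^1$ one-forms. It is again o-minimal \cite{Sp}. Real parameters are always allowed, and `definable' without qualification refers to $\cR$.

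We write $K$ and $H$ for the fields of germs at $x=+\infty$ of the functions definable in $\cR$ and in $\cP$. Both are {\it Hardy fields}, i.e., fields of germs of real functions stable under $D=\frac{d}{dx}$. Both are real closed and have constants $\R$. For $\cR=\Ran$, the field $K$ consists of the convergent real Puiseux series in $1/x$. To a monic operator $\cL\in K[D]$ we attach:\\
(a) the space $V$ of the germs at $+\infty$ of its real solutions,\\
(b) the differential field $L$ of real meromorphic germs generated by $V$ over $K$,\\
(c) the connected real algebraic group $G$ with $G(\C)={\rm Gal}(L(i)/K(i))$, and its Lie algebra $\fg$, which consists of the $K$-linear derivations of $L$ commuting with $D$.\\

The field $L$ is a real Picard--Vessiot field for $\cL$. By the theorem of Crespo, Hajto and van der Put \cite{CHP} there is no other one, so the real form $G$ is an invariant of $\cL$. Crespo and Hajto \cite{CH}, answering a question of Khovanskii, used the real Galois group to characterize solvability by real Liouville functions. Freitag \cite{Fr} found obstructions to membership in a Pfaffian chain. Freitag, Jimenez and Nagloo \cite{FJN} gave a Galois criterion for membership in a complex Pfaffian chain, in which, as in Singer's work \cite{Si}, the only simple group allowed is ${\rm PSL}_2$.

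These results concern towers of differential fields. Definability in $\cP$ is a much weaker requirement. It allows functions of several variables, composition, implicit functions, limits and all the functions of $\cR$. We prove that the real Galois theory still decides it.

\begin{theorem}\label{main}
Let $y\neq 0$ be a solution of $\cL$ which satisfies no homogeneous linear equation of lower order over $K$. The following are equivalent.\\
{\rm (a)} The germ $y$ is definable in $\cP$.\\
{\rm (b)} All germs in $V$ are definable in $\cP$.\\
{\rm (c)} $L$ is a Hardy field, and every simple factor of a Levi subalgebra of $\fg$ is isomorphic to $\fsl_2(\R)$.
\end{theorem}

\begin{remarks}{\rm
For $\cR=\Ran$, the first condition in (c) can be read off from the formal solutions of $\cL$ (Observation \ref{formal}). Moreover, $G(\C)$ is the identity component of the usual local Galois group at $\infty$. An analytic function on a compact interval is definable in $\Ran$. So the theorem, applied at the two ends of an interval, lists all holonomic functions of one variable which are definable in the Pfaffian closure of $\Ran$. For instance, for $\lambda>1$ the function
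\[ I_\lambda(x)=\int_0^\infty \frac{e^{-xt}\,dt}{\sqrt{t(t+1)(t+\lambda)}} \]
has a definable germ at $+\infty$ in this structure if and only if $\lambda=2$. The examples of \S 4 also show that neither condition in (c) can be dropped, and that $\fg$ cannot be replaced by its complexification.}\hfill$\Box$
\end{remarks}

The method is not confined to linear equations.

\begin{theorem}\label{special}
Let $\cR=\Ran$. None of the following germs at $+\infty$ is definable in $\cP$:\\
{\rm (a)} Euler's function $\Gamma$ and Riemann's function $\zeta$,\\
{\rm (b)} any solution of the first Painlev\'e equation $y''=6y^2-x$,\\
{\rm (c)} any solution of $y''=2y^3-xy$ with $y\sim\sqrt{x/2}$.\\
In particular, the Tracy--Widom distribution function $F_2$ is not definable in $\cP$.
\end{theorem}

The last assertion follows from (c). Indeed, $-(\log F_2)''=q^2$ for the Hastings--McLeod function $q$ \cite{TW}, and $q(-x)$ is a solution as in (c) \cite{HM}. Part (a) was proved in \cite{DMM2} for the smaller structure $\R_{\rm an,exp}$. Each of $\Gamma$ and $\zeta$ is definable in some o-minimal structure \cite{DS1,DS2}, so oscillation cannot exclude them.\\

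{\it We now state the results on which the proofs rest.} The first is a standard property of $\cP$ (see \cite{Sp}; the graph in question is a Rolle leaf).

\medskip\noindent
(R) Let $\varphi$ be a $C^1$ function, definable in $\cP$, on an open cell $U\subset\R^2$ lying over $(a,\infty)$. A solution $u:(a,\infty)\to\R$ of $u'=\varphi(x,u)$ with graph in $U$ is definable in $\cP$. In particular $\int h$ and $\exp\int h$ lie in $H$ for all $h\in H$.

\medskip
Let $M\subset\R^n$ be a definable $C^2$ manifold and let $TM=d_0\supset d_1\supset\cdots\supset d_k$ be definable $C^1$ distributions, $d_j$ of codimension $j$. Consider chains $M=W_0\supset\cdots\supset W_k$ in which $W_j$ is a Rolle leaf of the restriction of $d_j$ to $W_{j-1}$. In particular, $W_j$ is a submanifold with tangent spaces $d_j$. A {\it basic set} is an intersection $A\cap W_k$ with $A$ definable.

\begin{proposition}[{\rm \cite{LS}, Main Theorem, Corollary 1 and (P3)}]\label{LS}\ \\
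{\rm (a)} The sets definable in $\cP$ are the coordinate projections of the finite unions of basic sets.\\
{\rm (b)} Every basic set contains a finite union of basic sets of dimension at most $1$ with the same projection to the first coordinate axis.
\end{proposition}

\begin{proposition}[{\rm \cite{CHP}}]\label{unique}
Let $F\neq\R$ be a real closed differential field with constants $\R$. Two real Picard--Vessiot fields for the same differential module over $F$ are isomorphic over $F$.
\end{proposition}

A subfield $E\subset H$ is called {\it closed} if it is stable under all definable functions. It is then real closed and contains $\R$. The closed subfield generated by a tuple $z$ is written $\langle z\rangle$; thus $K=\langle x\rangle$. This closure is a pregeometry, and the words {\it independent}, {\it basis} and {\it rank} refer to it. An {\it $\cR$-derivation} $\delta:E\to H$ is a map such that
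\[ \delta\varphi(z)=\sum_j \frac{\partial\varphi}{\partial z_j}(z)\,\delta z_j \]
for all $z\in E^n$ and all definable $C^1$ functions $\varphi$ on an open set containing $z(x)$ for large $x$. An example is $D$. The values of an $\cR$-derivation on a basis can be prescribed arbitrarily and determine it. The bracket of two $\cR$-derivations is an $\cR$-derivation. For these facts see \cite{FK}, \S 2. The use of such derivations to prove non-definability goes back to \cite{Wi}; see also \cite{JKS}.

Let $\fa$ be the real Lie algebra of the $\cR$-derivations $H\to H$ which vanish on $K$ and commute with $D$. Let $\fa_F$ be the subalgebra of those which vanish on a subfield $F$. Theorems \ref{main} and \ref{special} both come from the following statement, which makes $\fa$ a Galois Lie algebra for $H/K$.

\begin{theorem}\label{galois}
{\rm (a)} Every finite subset of $H$ lies in a closed differential subfield of finite rank.\\
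{\rm (b)} Let $K\subset F\subset E$ be closed differential subfields of finite rank. Every $\cR$-derivation $E\to H$ vanishing on $F$ is an $H$-linear combination of restrictions of elements of $\fa_F$. The common kernel of $\fa_F$ on $H$ is $F$.\\
{\rm (c)} For every finite set $S\subset H$ there are subalgebras $\fa=\fa_0\supset\fa_1\supset\cdots\supset\fa_m$, each of codimension one in the preceding one, such that $\fa_m$ vanishes on $S$.
\end{theorem}

\section{The proof of Theorem \ref{main}}

\subsection{Reduction to a flag of foliations}

We say that $z\in H^n$ lies in a set $A\subset\R^n$ if $z(x)\in A$ for all large $x$. Put $E=\langle z\rangle$ and let $\Der(E)$ be the $E$-vector space of the $\cR$-derivations $E\to E$. Any definable set containing $z$ contains a definable analytic cell $C$ which contains $z$ and has dimension equal to the rank of $E$. The point $z$ is generic in $C$: a definable property which holds at $z$ holds on a definable open subset of $C$ containing $z$.

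The map $\delta\mapsto\delta z$ identifies $\Der(E)$ with the tangent space of $C$ at $z$. So, after shrinking $C$, a given $\delta$ comes from a definable analytic vector field $v$ on $C$ by $\delta\varphi(z)=(v\varphi)(z)$. Brackets of derivations correspond to brackets of vector fields. The $\cR$-derivations $E\to H$ form the space $H\otimes_E\Der(E)$.

\begin{lemma}\label{flag}
Every finite subset of $H$ lies in a closed differential subfield $E\supset K$ of finite rank with the following property. There are $E$-subspaces
\[ \Der(E)=\cF_0\supset\cF_1\supset\cdots\supset\cF_m=E\cdot D, \]
each closed under brackets and of codimension one in the preceding one.
\end{lemma}

\begin{proof}
Arrange the given germs in a tuple $f$ and apply both parts of Proposition \ref{LS} to the graph of $f$. This gives a basic set $A\cap W_k$ of dimension at most $1$ which projects into that graph and has points above $(x,f(x))$ for all large $x$. By definable choice in $\cP$, there is a tuple $z\in H^n$ which lies in $A\cap W_k$ and begins with $x,f$. Put $E=\langle z\rangle$, choose $C\subset A\cap M$ as above, and define
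\[ \cF_j=\{\delta\in\Der(E)\mid \delta z\in d_j(z)\},\qquad j=0,\dots,k. \]
Then $\cF_0=\Der(E)$, and $\cF_{j+1}$ has codimension at most one in $\cF_j$.

Let $\delta_1,\delta_2\in\cF_j$. After shrinking $C$, the corresponding vector fields $v_1,v_2$ are everywhere tangent to $d_j$. Take $x$ large and $p=z(x)$, a point of $W_j$. Let $\omega$ be a $C^1$ one-form near $p$ on $M$ which annihilates $d_j$. The manifold $W_j$ is $C^2$, because $d_j$ is $C^1$, and $\omega$ restricts to zero on it. Hence $d\omega$ vanishes on $T_pW_j=d_j(p)$, and
\[ \omega([v_1,v_2])(p)=-d\omega(v_1,v_2)(p)=0. \]
Thus $[v_1,v_2](p)\in d_j(p)$, and so $[\delta_1,\delta_2]\in\cF_j$.

Suppose that $\dim\cF_k\geq2$. After shrinking $C$, there are two pointwise independent vector fields on $C$ tangent to $d_k$. A curve tangent to $d_k$ which starts on $W_k$ stays on $W_k$ for a short time, by uniqueness for ordinary differential equations. So the two flows sweep out a surface in $C\cap W_k\subset A\cap W_k$, which is impossible.

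The curve $z$ lies in $W_k$, so the restriction of $D$ to $E$ belongs to $H\otimes\cF_k$. Since $Dx=1$, the space $\cF_k$ is spanned by one element $\delta$, and $D=\delta/\delta x$ on $E$. Therefore $E$ is a differential field and $\cF_k=E\cdot D$. It remains to delete repetitions from the chain.
\end{proof}

\subsection{The Lie algebra of $H$ over $K$}

\begin{proof}[Proof of Theorem \ref{galois}]
Part (a) is contained in Lemma \ref{flag}. For a closed differential subfield $E\supset K$ of finite rank, let $T(E)$ be the $H$-vector space of the $\cR$-derivations $E\to H$ vanishing on $K$. The formula $\nabla\delta=D\delta-\delta D$ makes $T(E)$ a finite dimensional differential module over $H$. Put $\fa(E)=\ker\nabla$. For $E'\subset E$, restriction is a surjective morphism $T(E)\to T(E')$.

First let $E$ be as in Lemma \ref{flag}. Let $T_j\subset T(E)$ be the $H$-span of $\{\delta\in\cF_j\mid\delta x=0\}$. Then $H\otimes\cF_j=H\cdot D\oplus T_j$, so $T_j$ has codimension $j$ and $T_m=0$. Since $[D,\cF_j]\subset\cF_j$, each $T_j$ is a submodule. Thus $T(E)$ is given by a triangular system. By (R) this system has a full set of solutions in $H$. In other words $T(E)$ is trivial: $T(E)=H\otimes_\R\fa(E)$.

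Quotients of trivial modules are trivial, and a surjection of trivial modules is surjective on horizontal vectors. Hence $T(E)$ is trivial for every $E$, and all the maps $\fa(E)\to\fa(E')$ are surjective. The fields $E$ form a directed system with union $H$, so $\fa=\varprojlim\fa(E)$. As the spaces $\fa(E)$ are finite dimensional, every map $\fa\to\fa(E)$ is surjective.

(b). The kernel of $T(E)\to T(F)$ is a submodule of a trivial module, hence is spanned by its horizontal vectors. These are restrictions of elements of $\fa_F$. If $g\in H\setminus F$, choose $E$ containing $F$ and $g$. Some $\cR$-derivation of $E$ vanishes on $F$ but not on $g$, and so does some element of $\fa_F$.

(c). Take $E\supset S$ as in Lemma \ref{flag} and put $\fa_j=\{\xi\in\fa\mid\xi|_E\in T_j\}$. The module $T_j$ is trivial, so $\fa_j$ has codimension $j$ in $\fa$. Clearly $\fa_m$ vanishes on $E$. Let $\xi,\eta\in\fa_j$ restrict to $\sum a_k\delta_k$ and $\sum b_k\delta_k$, with $\delta_k\in\cF_j$ and $a_k,b_k\in H$. Since the $\delta_k$ map $E$ to $E$, one has
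\[ [\xi,\eta]|_E=\sum_k(\xi b_k-\eta a_k)\,\delta_k+\sum_{k,l}a_kb_l\,[\delta_k,\delta_l]. \]
This lies in $H\otimes\cF_j$ and vanishes on $x$. Hence $\fa_j$ is a subalgebra.
\end{proof}

\subsection{Two lemmas on real Picard--Vessiot fields}

\begin{lemma}\label{dense}
Let $F$ be as in Proposition \ref{unique} and let $L/F$ be a real Picard--Vessiot field with group $G$ and Lie algebra $\fg$. Let $\fh\subset\fg$ be a subalgebra whose common kernel on $L$ is $F$. Then $[\fg,\fg]\subset\fh$. Moreover, in any algebraic representation of $G$, a subspace stable under $\fh$ is stable under $\fg$.
\end{lemma}

\begin{proof}
Let $G'\subset G(\C)$ be an algebraic subgroup whose Lie algebra contains $\fh$. Its fixed field in $L(i)$ is killed by $\fh$, hence equals $F(i)$. The Galois correspondence gives $G'=G(\C)$. Applied to the stabilizer of a subspace, this proves the second assertion. It also shows that $\fg\otimes\C$ is the algebraic hull of $\fh\otimes\C$. So $[\fg,\fg]=[\fh,\fh]$ by \cite{Bo}, Corollary 7.9.
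\end{proof}

\begin{lemma}\label{step}
Let $L$ be a Hardy field and $F\subset L\cap H$ a subfield. If $u\in L$ and $F(u,u')$ has transcendence degree at most one over $F$, then $u\in H$.
\end{lemma}

\begin{proof}
If $u$ is algebraic over $F$, it is a continuous root of a separable polynomial over $H$. It then agrees for large $x$ with one of the real root functions, and these lie in $H$.

Otherwise $P(u,u')=0$ for an irreducible $P\in F[U,Z]$ of positive degree in $Z$. Let $\Delta\in F[U]$ be the product of the leading coefficient and the discriminant of $P$ with respect to $Z$. Then $\Delta(u)$ is a nonzero element of a Hardy field, so it has no large zeros. For large $x$, the graph of $u$ therefore lies in one of the open cells cut out by the real roots of $\Delta$. On this cell the real roots $Z$ of $P$ are finitely many $C^1$ functions with disjoint graphs, all definable in $\cP$. By continuity, $u'=\varphi(x,u)$ for one of these functions $\varphi$. Now apply (R).
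\end{proof}

\subsection{The final step}

(a)$\Rightarrow$(b). Put $V_0=V\cap H$. The elements of $\fa$ commute with $\cL$, so they preserve $V_0$. Let $\cL_0\in H[D]$ be the monic operator of order $\dim V_0$ with solution space $V_0$. For $\xi\in\fa$, let $\cL_0^\xi$ be obtained by applying $\xi$ to the coefficients of $\cL_0$. For $w\in V_0$ one has
\[ \cL_0^\xi(w)=\xi(\cL_0w)-\cL_0(\xi w)=0. \]
The order of $\cL_0^\xi$ is less than $\dim V_0$, so $\cL_0^\xi=0$. By Theorem \ref{galois}(b), $\cL_0\in K[D]$. Since $y\in V_0$, the minimality of $\cL$ gives $V_0=V$.

\medskip
(b)$\Rightarrow$(c). Now $L\subset H$, so $L$ is a Hardy field. Restriction to $L$ is a homomorphism $\fa\to\fg$. Its image $\fh$ has common kernel $K$, by Theorem \ref{galois}(b). Hence $[\fg,\fg]\subset\fh$ by Lemma \ref{dense}. Theorem \ref{galois}(c), for a basis $S$ of $V$, gives subalgebras $\fh=\fh_0\supset\cdots\supset\fh_m=0$ with $\dim\fh_{j-1}/\fh_j\leq1$.

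Let $\fs$ be a simple factor of a Levi subalgebra. Then $\fs=[\fs,\fs]\subset\fh$. For the least $j$ with $\fs\not\subset\fh_j$, the subalgebra $\fs\cap\fh_j$ has codimension one in $\fs$. By Lie's classification of actions on the line, the only real simple Lie algebra of finite dimension with such a subalgebra is $\fsl_2(\R)$; see \cite{Ho}.

\medskip
(c)$\Rightarrow$(b). There is a chain $G=G_0\supset\cdots\supset G_r=\{1\}$ of connected algebraic subgroups defined over $\R$, in which the dimension drops by one at each step. To construct it, replace the split factors of type $A_1$ of $G$ modulo its radical, one at a time, by Borel subgroups. This leads to a connected solvable group. Its quotient by the unipotent radical is a real torus, hence isogenous to a product of one-dimensional real tori, which we remove one at a time. Finally, a unipotent group over $\R$ has a composition series with factors $\mathbb{G}_a$.

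The fixed field of $G_j(\C)$ in $L(i)$ is stable under complex conjugation, so it has the form $L_j(i)$ with $L_j\subset L$. We obtain differential fields $K=L_0\subset\cdots\subset L_r=L$, each of transcendence degree one over the preceding one. Lemma \ref{step} gives $L_j\subset H$ by induction on $j$.

\medskip
The implication (b)$\Rightarrow$(a) is trivial.\hfill$\Box$

\section{The proof of Theorem \ref{special}}

\subsection{The functions $\Gamma$ and $\zeta$}

The next lemma holds for any $\cR$. Its proof is the classical argument for H\"older's theorem, carried out with $\cR$-derivations.

\begin{lemma}\label{holder}
Let $f\in H$ satisfy $f(x+1)-f(x)\in K$. Then $p(D)f\in K$ for some nonzero real polynomial $p$.
\end{lemma}

\begin{proof}
Let $\delta$ run through the $\cR$-derivations of $H$ vanishing on $K$. By Theorem \ref{galois}(a), the linear forms $\delta\mapsto\delta f^{(j)}$ are dependent over $H$. Take $m$ minimal such that
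\[ \delta f^{(m)}=\sum_{j<m}a_j\,\delta f^{(j)}\quad\mbox{for all }\delta, \]
with $a_j\in H$. The $a_j$ are then unique. The shift $\sigma g=g(x+1)$ is an automorphism of $H$ which preserves $K$ and commutes with definable functions. So the relation holds for $\sigma^{-1}\delta\sigma$. Since $\delta\sigma f^{(j)}=\delta f^{(j)}$, this gives the same relation with $\sigma a_j$ in place of $a_j$. Hence $a_j$ is periodic, and so constant. Thus all $\delta$ kill $f^{(m)}-\sum a_jf^{(j)}$, and this germ lies in $K$.
\end{proof}

Let $\cR=\Ran$ and suppose that $\Gamma\in H$. The lemma applies to $f=(\log\Gamma)''$, because $f(x+1)-f(x)=-x^{-2}$. One has
\[ p(D)f=\int_0^\infty e^{-xt}\,\frac{t\,p(-t)}{1-e^{-t}}\,dt. \]
The fraction has poles, so its Taylor series $\sum c_kt^k$ has a finite radius of convergence. By Watson's lemma, $p(D)f$ has the divergent asymptotic expansion $\sum c_k\,k!\,x^{-k-1}$. This contradicts $p(D)f\in K$.

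Suppose that $\zeta\in H$. Then $\zeta$ lies in a closed differential subfield $E$ of finite rank. The value group of $E$, for the valuation by order of growth, has finite dimension over $\mathbb{Q}$. Indeed, for $\Ran$ each generator raises this dimension by at most one (\cite{DMM1}, \S 3). On the other hand, $E$ contains
\[ \prod_{n<N}(D+\log n)\,\zeta\ \sim\ c_N\,N^{-x},\qquad c_N\neq0, \]
for every $N$. For prime $N$ the values of these germs are independent over $\mathbb{Q}$. This contradiction completes the proof of (a).

\subsection{An obstruction in the third variational equation}

In this subsection $\cR$ is again arbitrary. Let $s=(s_1,s_2)$ be constant indeterminates, put $\partial_j=\partial/\partial s_j$, and consider the vector field
\[ X=s_1s_2\,(s_1\partial_1-s_2\partial_2). \]
Variational equations and Lie algebras of planar vector fields were used by Casale \cite{Ca} and by Casale and Weil \cite{CW} to prove irreducibility of Painlev\'e equations. The proposition below adapts that idea to $\fa$. The map $\rho$ in its proof is a form of the realization of Guillemin and Sternberg \cite{GS}.

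\begin{proposition}\label{twist}
Let $y\in H$ satisfy $y''=f(x,y)$, where $f$ is a polynomial in $y$ over $K$. Suppose that $y,y'$ are independent over $K$, and put $E=\langle x,y,y'\rangle$. Let $\Omega\supset E$ be a real differential field with constants $\R$. Let $\hat Y\in\Omega[s]/(s)^4$ be a solution of the same equation, with $\hat Y(0)=y$ and with linear coefficients independent over $\R$. Then no $E$-linear derivation $\partial$ of $\Omega$ commuting with $D$ satisfies $\partial\hat Y=X\hat Y$.
\end{proposition}

\begin{proof}
Suppose that $\partial$ exists. For $\xi\in\fa$, the germ $\xi y$ solves $u''=f_y(x,y)u$. By Theorem \ref{galois}(b), the vectors $(\xi y,\xi y')$ span $H^2$. So every solution of this linear equation lies in $H$ and has the form $\xi y$.

Call $Y\in H[[s]]$ a {\it family} if $Y''=f(x,Y)$, $Y(0)=y$ and the linear coefficients of $Y$ are independent over $\R$. By variation of constants and (R), families exist, and a family modulo $(s)^4$ extends to a family.

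\medskip
{\it The Galois group.} Consider the differential module $E[u,v]/(u,v)^4$ over $E$, with $Du=v$ and $Dv=f(x,y+u)-f(x,y)$. The substitution $u=Y-y$, $v=Y'-y'$ trivializes it. Hence the coefficients of degree at most $3$ of $Y$ and $Y'$ generate a real Picard--Vessiot field $L_3\subset H$ for this module. The same holds for $\hat Y$ inside $\Omega$. By Proposition \ref{unique} we may identify the two fields, and then choose $Y$ with $Y\equiv\hat Y$ modulo $(s)^4$.

The Galois group $G_3$ of $L_3/E$ acts on $Y$ modulo $(s)^4$ by substitutions in $s$. This identifies it with an algebraic group of $3$-jets of automorphisms of the plane fixing $0$. The derivation $\partial$ preserves $L_3$, so $X$ lies in the Lie algebra of $G_3$.

\medskip
{\it The action of $\fa$.} Let $\fa$ act on $H[[s]]$ coefficientwise. For $\xi\in\fa$, the series $\xi Y$ solves $Z''=f_y(x,Y)Z$. The solutions of this equation in $H[[s]]$ form a free $\R[[s]]$-module with basis $\partial_1Y,\partial_2Y$. So $\xi Y=\rho(\xi)Y$ for a unique formal vector field $\rho(\xi)$ with real coefficients, and $\rho([\xi,\eta])=-[\rho(\xi),\rho(\eta)]$. Put $\fh=\rho(\fa)$. Every constant vector field is the constant term of an element of $\fh$.

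The form $dY\wedge dY'$, with $d$ taken in $s$, equals $w(s)\,ds_1\wedge ds_2$, where $w$ is the Wronskian of $\partial_1Y$ and $\partial_2Y$. Thus $w\in\R[[s]]$ and $w(0)\neq0$. This form is killed by $\fa$, and is therefore preserved by $\fh$.

Let $\gr\fh$ be the graded Lie algebra spanned by the terms of lowest degree of the elements of $\fh$. These terms are divergence free. Passing to Hamiltonians, we regard $\gr\fh$ as a subalgebra of the Poisson algebra
\[ \fp=\R[s_1,s_2]/\R=\bigoplus_{d\geq1}S^d, \]
where $S^d$ consists of the forms of degree $d$. We have seen that $S^1\subset\gr\fh$. Recall that $S^2\cong\fsl_2(\R)$ acts irreducibly on each $S^d$.

\medskip
{\it We claim that $\gr\fh=\fp$.} The group $G_3$ acts on the formal vector fields modulo those with coefficients in $(s)^3$. Let $\bar\fh$ be the image of $\fh$ in this space. The algebra $\fa_E$ preserves $L_3$ and stabilizes $\bar\fh$. Its common kernel on $L_3$ is $E$, by Theorem \ref{galois}(b). By Lemma \ref{dense}, $[X,\bar\fh]\subset\bar\fh$.

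Apply this to elements with constant terms $\partial_1$ and $\partial_2$. It follows that $[X,\partial_1]$ and $[X,\partial_2]$ lie in $\gr\fh$. Their Hamiltonians are nonzero multiples of $s_1s_2^2$ and $s_1^2s_2$. Brackets with $S^1$ now give $S^2\subset\gr\fh$, and irreducibility gives $S^3\subset\gr\fh$. Since $\{S^3,S^d\}=S^{d+1}$, the claim follows.

\medskip
{\it The contradiction.} Take the chain $\fa_j$ of Theorem \ref{galois}(c) for $S=\{y\}$. Passing to lowest terms does not increase codimension. So each graded subalgebra $\gr\rho(\fa_j)$ has codimension at most one in the preceding one. The first is $\fp$, and the last meets $S^1$ trivially. Hence $\fp$ has a graded subalgebra $\mathfrak b$ of codimension exactly one.

There is a single degree $d$ with $S^d\not\subset\mathfrak b$. If $d\neq2$, then $\mathfrak b\cap S^d$ is an $S^2$-stable hyperplane in the irreducible module $S^d$ of dimension $d+1\geq2$. If $d=2$, then $\mathfrak b$ contains $\{S^1,S^3\}=S^2$. Both cases are impossible.
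\end{proof}

\subsection{The Painlev\'e equations}

Let $\cR=\Ran$ and suppose that $y\in H$ is as in (b) or (c) of Theorem \ref{special}. We call these cases I and II and write the equation as $y''=f(x,y)$. Put $t=x^{-1/2}$ in case I and $t=x^{-1}$ in case II. Let $\hat K$ be the field of formal real Puiseux series in $1/x$.

We use two facts from \cite{DMM1}, \S 2. First, with restricted analytic functions evaluated by Taylor series, $\hat K$ is an elementary extension of $K$. Second, a subfield of $\hat K$ containing $\R$ is definably closed if it is stable under restricted analytic functions and roots of positive elements. We also use that $w=O(x^k)$ implies $w'=O(x^{k-1})$ for $w\in H$.

\medskip\noindent
{\it Step 1. The asymptotic expansion.} In case I, suppose that $y^2/x\to\infty$. Then $y''\geq y^2$ for large $x$, so $y$ tends to $+\infty$ and blows up at a finite point. Hence $y=O(x^{1/2})$ and $y''=O(x^{-3/2})$, which gives $y\sim\pm\sqrt{x/6}$.

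In both cases there is a formal solution $\hat y\in x^{1/2}\R[[t]]$ with the same leading term as $y$. Put $a=f_y(x,\hat y)$, so $a=12\hat y$ in case I and $a=6\hat y^2-x$ in case II. The series $a$ lies in $\R((t))$ and has order $-1$ in $t$.

Let $y_N$ be a truncation of $\hat y$ which solves the equation up to $O(x^{-N})$. Then $w=y-y_N$ satisfies $w''=Aw+O(x^{-N})$ with $A\sim a$. So $w=O(x^k)$ implies $w=O(x^{k-5/2})+O(x^{-N})$. It follows that $y$ has the asymptotic expansion $\hat y$.

The series $\hat y$ diverges. Otherwise its sum would be a two-valued solution near $\infty$, whereas all solutions of these two equations are meromorphic on $\C$ \cite{GLS}. Hence $y\notin K$, and $\xi y\neq0$ for some $\xi\in\fa$. This germ lies in $H$ and solves $u''=f_y(x,y)u$. If $y\sim-\sqrt{x/6}$, all nonzero solutions of the latter equation oscillate, a contradiction. So from now on $a>0$.

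\medskip\noindent
{\it Step 2. The series $\hat y'$ is not in the definable closure of $K\cup\{\hat y\}$.} Write $x^{-1/2}\hat y=p_N(t)+t^Nz_N$, with $p_N$ a polynomial and $z_N\in t\R[[t]]$. Let $B$ be the set of all series
\[ t^{-n}\,\Phi(t^{1/m},z_N), \]
where $n,m,N$ are positive integers and $\Phi$ is a convergent real power series in two variables. For $N'>N$, the series $z_N$ is a polynomial in $t$ plus $t^{N'-N}z_{N'}$. Taking $N'$ large, we can therefore write a nonzero element of $B$ as $t^{k/m}\Psi(t^{1/m},z_{N'})$ with $\Psi$ convergent and $\Psi(0,0)\neq0$. Hence $B$ is a field, stable under roots of positive elements and restricted analytic functions. It contains $K$ and $\hat y$, and so their definable closure.

Suppose that $x^{-1/2}\hat y'=t^{-n}\Phi(t^{1/m},z_N)$. The left side lies in $\R((t))$. The monomials of $\Phi$ whose first exponent is not divisible by $m$ contribute only to fractional powers of $t$. Discarding them, we may take $m=1$. Thus $\hat y'=\varphi(x,\hat y)$ for the definable function
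\[ \varphi(x,U)=x^{1/2}t^{-n}\,\Phi\bigl(t,\,t^{-N}(x^{-1/2}U-p_N(t))\bigr). \]
The series $r=\varphi_U(x,\hat y)$ lies in $\R((t))$.

The identity $\varphi_x+\varphi\varphi_U=f(x,U)$ holds at $U=\hat y$. Since $\hat y\notin K$, it holds on an interval of $\hat K$ around $\hat y$, by o-minimality. Differentiating it in $U$ gives $r'+r^2=a$. But for $r\in\R((t))$, the order of $r'+r^2$ is either nonnegative or even. This contradicts the order of $a$.

\medskip\noindent
{\it Step 3. An embedding of $E=\langle x,y,y'\rangle$ in $\hat K$.} The germ $y$ and the series $\hat y$ define the same cut over $K$. By o-minimality there is an elementary embedding $\varepsilon:\langle x,y\rangle\to\hat K$ over $K$ with $\varepsilon(y)=\hat y$. As $\varepsilon$ preserves the order, $\varepsilon(g)$ is the asymptotic expansion of $g$.

The germ $y'$ has the expansion $\hat y'$, which is not in the image of $\varepsilon$ by Step 2. Hence $y'\notin\langle x,y\rangle$, and the cuts of $y'$ and $\hat y'$ correspond under $\varepsilon$. So $y,y'$ are independent over $K$, and $\varepsilon$ extends to $E$. The extension is again given by asymptotic expansion, so it commutes with $D$.

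\medskip\noindent
{\it Step 4. A logarithmic term.} Write
\[ f(x,\hat y+u)-f(x,\hat y)=au+bu^2+cu^3. \]
Let $r_\pm\in\hat K$ be the solutions of $r'+r^2=a$ with $r_\pm\sim\pm\sqrt a$. Put $\Omega=\hat K(u_+,\ell)$, where $u_+$ and $\ell$ are indeterminates with $u_+'=r_+u_+$ and $\ell'=1/x$. This is a real field with constants $\R$, and it contains $E$ by Step 3. The element $u_-=\bigl((r_+-r_-)u_+\bigr)^{-1}$ satisfies $u_-'=r_-u_-$, and $u_+u_-\sim1/(2\sqrt a)$.

We look for a solution modulo $(s)^4$ of the form
\[ \hat Y=\hat y+(s_1+s_1^2s_2h_+)u_++(s_2+s_1s_2^2h_-)u_-+\sum g_{jk}\,(s_1u_+)^j(s_2u_-)^k. \]
The sum runs over the pairs with $2\leq j+k\leq3$ and $|j-k|\neq1$. For such a pair, and $\varrho=jr_++kr_-$, the operator $D^2-a$ acts on the coefficient of $u_+^ju_-^k$ by
\[ g\mapsto g''+2\varrho g'+(\varrho'+\varrho^2-a)g. \]
On $\hat K$ the dominant part of this operator is multiplication by $((j-k)^2-1)a$, so the operator is bijective. This determines all $g_{jk}\in\hat K$, and
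\[ g_{20}\sim g_{02}\sim\frac{b}{3a},\qquad g_{11}\sim-\frac{2b}{a}. \]
The two remaining equations are $h_\pm''+2r_\pm h_\pm'=\beta_\pm u_+u_-$, where
\[ \beta_+=2b(g_{11}+g_{20})+3c,\qquad \beta_-=2b(g_{11}+g_{02})+3c. \]
They have solutions $h_\pm'\in\hat K$ with
\[ h_\pm'\sim\pm\frac{\beta_\pm}{4a}\sim\pm\frac1{4a}\Bigl(3c-\frac{10b^2}{3a}\Bigr)\sim\pm\frac{\kappa}{x}. \]
In case I one has $a^2\sim24x$, $b=6$, $c=0$, and so $\kappa=-5/4$. In case II one has $a\sim2x$, $b^2\sim18x$, $c=2$, and so $\kappa=-3$. We can therefore take $h_\pm\in\pm\kappa\ell+\hat K$. The derivation $\partial=\kappa^{-1}\partial/\partial\ell$ of $\Omega$ is $E$-linear and commutes with $D$. Modulo $(s)^4$ it satisfies
\[ \partial\hat Y=s_1^2s_2u_+-s_1s_2^2u_-=X\hat Y. \]
This contradicts Proposition \ref{twist} and proves Theorem \ref{special}.\hfill$\Box$

\section{Comments and Examples}

In this section $\cR=\Ran$. The operator $\cL$ has a basis of formal solutions $e^qx^\mu\sum_kh_k(\log x)^k$. Here $q$ is a complex polynomial in a root of $x$ without constant term, $\mu\in\C$, and the $h_k$ are formal Puiseux series.

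\begin{observation}\label{formal}
$L$ is a Hardy field if and only if all $q$ and all $\mu$ are real.
\end{observation}

\begin{proof}
Choose a nonsingular direction close to the positive axis. Multisummation in this direction is a homomorphism of differential $K(i)$-algebras, which sends each $h_k$ to a germ at $+\infty$ asymptotic to it (\cite{PS}, Chapter 7). It turns the formal solutions into a basis of $V\otimes\C$.

Suppose that all $q$ and $\mu$ are real. A nonzero element of the differential ring generated by $V$ over $K$ is a finite sum of terms $h\,e^qx^\mu(\log x)^k$. Here each $h$ is the multisum of a nonzero series, and the triples $(q,\ \mu\bmod\mathbb{Q},\ k)$ are distinct. One term dominates the others, so the element has no large zeros. Thus $L$ is a Hardy field.

If some pair $(q,\mu)$ is not real, there is a solution $e^qx^\mu h$ whose argument tends to $\pm\infty$. Its real part lies in $V$ and changes sign infinitely often.
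\end{proof}

\noindent{\bf Examples.}\\
(1). The function $y=\int_0^\infty e^{-xt}(1+t^2)^{-1}dt$ satisfies $y''+y=1/x$. It is completely monotone and its Galois group is solvable. Its asymptotic series diverges, so $y\notin K$. If $y$ were in $H$, some $\xi y$ would be a nonzero solution of $u''+u=0$ in $H$, which is impossible. So $\cP$ does not define all Laplace transforms of rational functions. For equations of this kind, oscillation of differences shows only that two distinct solutions cannot be definable in the same o-minimal structure; compare \cite{RSS}.

\medskip\noindent
(2). Let $\lambda>1$ and $P(t)=t(t+1)(t+\lambda)$. Integration by parts shows that the function $I_\lambda$ of Remarks 1.2 is killed by
\[ xP(-D)-\tfrac12P'(-D). \]
The formal solutions are $e^{\alpha x}x^{-1/2}h_\alpha$ for $\alpha\in\{0,1,\lambda\}$. They arise by expanding $P^{-1/2}$ at $-\alpha$ and transforming term by term. So $L$ is a Hardy field, and all three series $h_\alpha$ diverge.

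By this divergence, the operator has no right factor of order one over $K(i)$. Neither has its adjoint, which is obtained, up to sign, by $x\mapsto-x$. Hence the operator is irreducible, and $[\fg,\fg]\otimes\C$ is $\fsl_3$ or $\mathfrak{so}_3$. The exponential torus provides an element of $\fg\otimes\C$ with eigenvalues $0,1,\lambda$. In the case of $\mathfrak{so}_3$ these must form an arithmetic progression. Thus $I_\lambda\notin H$ for $\lambda\neq2$, by Theorem \ref{main}.

For $\lambda=2$ one has
\[ I_2(x)=\sqrt{x/2\pi}\;e^x\,K_{1/4}(x/2)^2, \]
where $K_\nu$ is the modified Bessel function. Indeed, both sides solve the equation and are asymptotic to $\sqrt{\pi/2x}$. For real $\nu$ the modified Bessel equation satisfies condition (c) of Theorem \ref{main}, so $I_2\in H$.

\medskip\noindent
(3). Let $\nu\in\C\setminus\R$ have irrational real part. The function $\sqrt x\,K_\nu(x)$ solves $w''=\bigl(1+(\nu^2-\frac14)x^{-2}\bigr)w$. Let $V$ be the space of the real parts of the solutions, and $\cL$ the corresponding operator of order four. Its formal solutions have $q=\pm x$ and $\mu=0$, so $L$ is a Hardy field.

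The equations for $\nu$ and $\bar\nu$ are irreducible over $K(i)$, again by divergence, so each has group ${\rm SL}_2$. By Goursat's lemma, either $G(\C)={\rm SL}_2\times{\rm SL}_2$ or the two adjoint modules are isomorphic over $K(i)$. In the second case the $m$th powers of their monodromies are conjugate for some $m\geq1$. These have eigenvalues $1,e^{\pm4\pi im\nu}$ and $1,e^{\pm4\pi im\bar\nu}$, which is excluded by the choice of $\nu$.

So $G(\C)={\rm SL}_2\times{\rm SL}_2$, and complex conjugation exchanges the factors. Therefore $\fg$ is $\fsl_2(\C)$, regarded as a real Lie algebra, and it acts irreducibly on $V$. By Theorem \ref{main}, ${\rm Re}\,K_\nu\notin H$. The complexification of $\fg$ is that of $\fsl_2(\R)\times\fsl_2(\R)$, which the theorem allows. The obstruction lies in the real form alone.

\bigskip
Proposition \ref{twist} applies to any equation $y''=f(x,y)$ polynomial in $y$. One may expect the method to exclude other non-classical Painlev\'e transcendents at their irregular singular points as well. We have verified this only in the cases of Theorem \ref{special}.

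\begin{thebibliography}{DMM2}
\footnotesize
\bibitem[Bo]{Bo} A.~Borel, {\it Linear Algebraic Groups}, 2nd ed., Springer, 1991.
\bibitem[Ca]{Ca} G.~Casale, Le groupo\"{\i}de de Galois de $P_1$ et son irr\'eductibilit\'e, Comment. Math. Helv. 83 (2008), 471--519.
\bibitem[CW]{CW} G.~Casale, J.-A.~Weil, Galoisian methods for testing irreducibility of order two nonlinear differential equations, Pacific J. Math. 297 (2018), 299--337.
\bibitem[CH]{CH} T.~Crespo, Z.~Hajto, Real Liouville extensions, Comm. Algebra 43 (2015), 2089--2093.
\bibitem[CHP]{CHP} T.~Crespo, Z.~Hajto, M.~van der Put, The unicity of real Picard--Vessiot fields, preprint, 2013. See also: Real and $p$-adic Picard--Vessiot fields, Math. Ann. 365 (2016), 93--103.
\bibitem[DMM1]{DMM1} L.~van den Dries, A.~Macintyre, D.~Marker, The elementary theory of restricted analytic fields with exponentiation, Ann. of Math. 140 (1994), 183--205.
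\bibitem[DMM2]{DMM2} L.~van den Dries, A.~Macintyre, D.~Marker, Logarithmic-exponential power series, J. London Math. Soc. 56 (1997), 417--434.
\bibitem[DS1]{DS1} L.~van den Dries, P.~Speissegger, The real field with convergent generalized power series, Trans. Amer. Math. Soc. 350 (1998), 4377--4421.
\bibitem[DS2]{DS2} L.~van den Dries, P.~Speissegger, The field of reals with multisummable series and the exponential function, Proc. London Math. Soc. 81 (2000), 513--565.
\bibitem[FK]{FK} A.~Fornasiero, E.~Kaplan, Generic derivations on o-minimal structures, J. Math. Log. 21 (2021); arXiv:1905.07298.
\bibitem[Fr]{Fr} J.~Freitag, Not Pfaffian, arXiv:2109.09230.
\bibitem[FJN]{FJN} J.~Freitag, L.~Jimenez, J.~Nagloo, Special classes of functions, arXiv:2604.26187.
\bibitem[GLS]{GLS} V.~Gromak, I.~Laine, S.~Shimomura, {\it Painlev\'e Differential Equations in the Complex Plane}, de Gruyter, 2002.
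\bibitem[GS]{GS} V.~Guillemin, S.~Sternberg, An algebraic model of transitive differential geometry, Bull. Amer. Math. Soc. 70 (1964), 16--47.
\bibitem[HM]{HM} S.~P.~Hastings, J.~B.~McLeod, A boundary value problem associated with the second Painlev\'e transcendent and the Korteweg--de Vries equation, Arch. Rational Mech. Anal. 73 (1980), 31--51.
\bibitem[Ho]{Ho} K.~H.~Hofmann, Lie algebras with subalgebras of co-dimension one, Illinois J. Math. 9 (1965), 636--643.
\bibitem[JKS]{JKS} G.~Jones, J.~Kirby, T.~Servi, Local interdefinability of Weierstrass elliptic functions, J. Inst. Math. Jussieu 15 (2016), 673--691.
\bibitem[LS]{LS} J.-M.~Lion, P.~Speissegger, The theorem of the complement for nested subpfaffian sets, Duke Math. J. 155 (2010), 35--90; arXiv:math/0602196.
\bibitem[PS]{PS} M.~van der Put, M.~F.~Singer, {\it Galois Theory of Linear Differential Equations}, Springer, 2003.
\bibitem[RSS]{RSS} J.-P.~Rolin, F.~Sanz, R.~Sch\"afke, Quasi-analytic solutions of analytic ordinary differential equations and o-minimal structures, Proc. London Math. Soc. 95 (2007), 413--442.
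\bibitem[Si]{Si} M.~F.~Singer, Solving homogeneous linear differential equations in terms of second order linear differential equations, Amer. J. Math. 107 (1985), 663--696.
\bibitem[Sp]{Sp} P.~Speissegger, The Pfaffian closure of an o-minimal structure, J. Reine Angew. Math. 508 (1999), 189--211.
\bibitem[TW]{TW} C.~A.~Tracy, H.~Widom, Level-spacing distributions and the Airy kernel, Comm. Math. Phys. 159 (1994), 151--174.
\bibitem[Wi]{Wi} A.~J.~Wilkie, Some local definability theory for holomorphic functions, in {\it Model Theory with Applications to Algebra and Analysis}, vol.~1, Cambridge Univ. Press, 2008, 197--213.
\end{thebibliography}

\end{document}
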